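\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage{amssymb,hyperref}

\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IF}{\mathbb{F}}
\newcommand{\cald}{\mathcal{D}}
\newcommand{\calb}{\mathcal{B}}
\newcommand{\calk}{\mathcal{K}}
\newcommand{\call}{\mathcal{L}}
\newcommand{\calv}{\mathcal{V}}
\newcommand{\RFRS}{\textup{RFRS}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\F}{\mathrm{F}}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\Tor}{Tor}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{addendum}[theorem]{Addendum}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\title[Aspherical RFRS manifolds that do not fibre]{Closed aspherical manifolds with
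  RFRS fundamental group that do not fibre over the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  In every dimension at least five we construct a closed aspherical smooth manifold which
  does not virtually fibre over the circle, although its fundamental group is compact
  special, hence \RFRS, and its $L^2$-Betti numbers vanish over every field. This
  disproves a conjecture of Kielak and strengthens a theorem of Hughes, Leary and L\"uck,
  whose examples are not virtually \RFRS. The square of each of our manifolds does fibre,
  which answers a question of the same authors. We also show that Fisher's virtual fibring
  theorem for \RFRS-groups does not extend from fields to the integers.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

Agol's proof that closed hyperbolic $3$-manifolds virtually fibre~\cite{Agol2013} ends with
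an appeal to a group theoretic criterion~\cite{Agol2008}: a closed aspherical $3$-manifold
virtually fibres over the circle as soon as its fundamental group is residually finite
rationally solvable (\RFRS). We say that a closed manifold \emph{fibres} if it is the total
space of a fibre bundle over $S^1$, and that it \emph{virtually fibres} if one of its
finite covers does. This paper is about what remains of Agol's criterion in higher
dimensions.

If a closed aspherical manifold fibres, then its fundamental group maps onto $\IZ$ with a
kernel which is finitely presented (\emph{type} $\F_2$) and of \emph{type} $\FP$. The latter
means that the trivial module $\IZ$ has a finite resolution by finitely generated projective
modules. By work of Farrell~\cite{Farrell} the converse holds in dimensions at least six,
provided that the Farrell--Jones Conjecture holds for the group. For a finiteness property
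$(P)$, a group \emph{virtually $(P)$-fibres} if a subgroup of finite index maps onto $\IZ$
with kernel of type $(P)$.

The $L^2$-Betti numbers of a virtually fibring manifold vanish~\cite{Lueck}. For a
\RFRS-group the same is true of their analogues over any field, and Avramidi, Okun and
Schreve showed that prime characteristic gives new obstructions~\cite{AOS21,AOS24}. There
are also strong converses for \RFRS-groups. Kielak~\cite{Kielak} proved that such a group,
if infinite and finitely generated, virtually $\F_1$-fibres exactly when its first
$L^2$-Betti number is zero. Fisher~\cite{Fisher} extended this to $\FP_n(F)$ for every $n$
and every field $F$, and Fisher, Italiano and Kielak~\cite{FIK} treated all fields at once.
These results led to the following conjecture in Kielak's ICM survey.

\begin{conjecture}[Kielak~\cite{KielakICM}]\label{con:Kielak}
  A closed aspherical manifold with \RFRS\ fundamental group virtually fibres if and only
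  if all its $L^2$-Betti numbers over all fields vanish.
\end{conjecture}

Hughes, Leary and L\"uck~\cite{HLL} recently showed that neither hypothesis can be dropped.
Their Theorem~3.1 gives counterexamples that are not aspherical. Their Theorem~5.5 gives
aspherical counterexamples in all dimensions at least three, with residually (torsionfree
and nilpotent) fundamental groups. These are built from circle bundles and are not
virtually \RFRS, see~\cite[Remark~5.3]{HLL}. So Conjecture~\ref{con:Kielak} itself was left
open.

We prove three results.

\begin{itemize}
\item Conjecture~\ref{con:Kielak} is false in every dimension at least five
  (Theorem~\ref{the:main}). The fundamental groups of our counterexamples are commutator
  subgroups of right-angled Coxeter groups, so they are compact special as well as
  residually (torsionfree and nilpotent). They do not virtually $\F_2$-fibre, which is best
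  possible by Kielak's theorem. In dimensions at least five this contains
  \cite[Theorem~5.5]{HLL}. The manifolds even carry locally CAT(0) metrics
  (Addendum~\ref{add:CAT0}).

\item If $M$ is one of these manifolds, then $M\times M$ fibres, and so does the product of
  $M$ with any closed orientable surface of genus at least two
  (Theorem~\ref{the:products}). This answers both parts of the question which closes
  \cite[Section~6]{HLL}.

\item There is a \RFRS-group of type $\F$ whose $L^2$-Betti numbers vanish over every field
  and which does not virtually $\FP_2(\IZ)$-fibre (Theorem~\ref{the:integral}). This is an
  aspherical version of the phenomenon behind \cite[Theorem~3.1]{HLL}, but we obtain it
  only for a group and not for a closed manifold.
\end{itemize}

The obstruction in the first result is classical. Davis~\cite{Davis83} used flag
triangulations $L$ of homology spheres to build closed aspherical manifolds whose universal
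covers are not simply connected at infinity, and such manifolds cannot virtually fibre. The
difficulty is to choose $L$ so that all $L^2$-Betti numbers vanish. For certain
triangulations of genuine spheres this was done in~\cite{AOS25}. Our contribution is an
explicit triangulation of a spun homology sphere on which the combinatorial game of
Jankiewicz, Norin and Wise~\cite{JNW} can be played so that every ascending and descending
link is homotopy equivalent to one acyclic $2$-complex. The Morse theory of Bestvina and
Brady~\cite{BB} then produces a kernel of type $\FP$.

We do not settle dimension four. Section~\ref{sec:low} explains that the bound five in
Theorem~\ref{the:main} is optimal unless some three-dimensional Poincar\'e duality group
fails to be finitely presented. It also lists the questions we leave open.

\tableofcontents

\section{Preliminaries}\label{sec:preliminaries}

\subsection{Fibring and \texorpdfstring{$L^2$}{L2}-Betti numbers}

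For a finitely generated \RFRS-group $G$ and a field $F$, let $\cald_{F[G]}$ be the
Hughes-free skew field containing $F[G]$, see~\cite{Jaikin}. Write
$b_n^{(2)}(G;\cald_{F[G]})$ for the dimension of $H_n(G;\cald_{F[G]})$ over $\cald_{F[G]}$.
For $F=\IQ$ this is the usual $L^2$-Betti number.

\begin{theorem}[{\cite[Theorem~6.4]{Fisher}}]\label{the:mapping_torus}
  If a \RFRS-group $G$ maps onto $\IZ$ with kernel of type $\FP_n(F)$, then
  $b_i^{(2)}(G;\cald_{F[G]})=0$ for all $i\le n$.
\end{theorem}

A \emph{Farrell--Jones group} is a group satisfying the Full Farrell--Jones Conjecture.
This class contains the finite-dimensional CAT(0)-groups and is closed under finite direct
products, see~\cite[Section~2.3]{HLL}. We use Farrell's theorem in the following form.

\begin{theorem}[{\cite{Farrell}, \cite[Theorem~2.6 and Remark~2.7]{HLL}}]\label{the:Farrell}
  Let $M$ be a connected closed aspherical smooth manifold of dimension at least six such
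  that $\pi_1(M)$ is a Farrell--Jones group. If $\pi_1(M)$ maps onto $\IZ$ with a finitely
  presented kernel of type $\FP$, then $M$ fibres smoothly.
\end{theorem}

\subsection{Simple connectivity at infinity}

Let a group $G$ act properly and cocompactly on a simply connected complex $X$. Then $G$ is
\emph{simply connected at infinity} if every compact $C\subseteq X$ lies in a compact $D$
such that all loops in $X\setminus D$ are nullhomotopic in $X\setminus C$. This does not
depend on $X$, so it is unchanged by passing to a subgroup of finite index.

\begin{theorem}[Jackson~\cite{Jackson}]\label{the:Jackson}
  Let $1\to\Delta\to H\to Q\to1$ be an exact sequence of infinite finitely presented
  groups. If $\Delta$ or $Q$ has one end, then $H$ is simply connected at infinity.
\end{theorem}

\begin{lemma}\label{lem:obstruction}
  Let $H$ be the fundamental group of a closed aspherical manifold of dimension at least
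  three. If $H$ has an infinite finitely presented normal subgroup $\Delta$ of infinite
  index, then $H$ is simply connected at infinity.
\end{lemma}
\begin{proof}
  The group $Q=H/\Delta$ is infinite and finitely presented. By Theorem~\ref{the:Jackson}
  it suffices to exclude the case where $\Delta$ and $Q$ both have more than one end. In
  that case $H^1(\Delta;\IF_2[\Delta])$ and $H^1(Q;\IF_2[Q])$ are non-zero. Consider the
  Hochschild--Serre spectral sequence with coefficients in $\IF_2[H]$. Its bottom row
  vanishes because $\Delta$ is infinite. Because $\Delta$ is finitely generated,
  $H^1(\Delta;\IF_2[H])$ is a free $\IF_2[Q]$-module of rank
  $\dim_{\IF_2}H^1(\Delta;\IF_2[\Delta])$. Hence $E_\infty^{1,1}=E_2^{1,1}\ne0$, and so
  $H^2(H;\IF_2[H])\neq0$. This contradicts Poincar\'e duality.
\end{proof}

\subsection{Right-angled Coxeter groups}\label{subsec:Coxeter}

Let $L$ be a finite flag complex with vertex set $V$, let $W_L$ be its right-angled Coxeter
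group, and let $C_L=[W_L,W_L]$. Let $P_L\subseteq[-1,1]^V$ be the union of those faces
whose set of free coordinates is empty or spans a simplex of $L$. This cube complex is
non-positively curved, all its vertex links are copies of $L$, and $\pi_1(P_L)=C_L$,
see~\cite[Chapter~1]{DavisBook}. The group $C_L$ is compact special in the sense
of~\cite{HW} and embeds in a right-angled Artin group. It is therefore residually
(torsionfree and nilpotent), see~\cite[Section~3]{AOS25}, and \RFRS,
see~\cite{Agol2008,KS}.

\begin{theorem}[{Davis~\cite{Davis83}, \cite[Theorem~9.2.2]{DavisBook}}]\label{the:Davis}
  If $L$ is a flag triangulation of a homology sphere of dimension at least three and
  $\pi_1(L)\ne1$, then $W_L$ is not simply connected at infinity.
\end{theorem}

The next lemma is Davis's construction~\cite{Davis83}. We recall it in order to account for
the smooth structure.

\begin{lemma}\label{lem:manifold}
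  Let $d\ge5$ and let $L$ be a flag complex which is a closed PL-manifold with the integral
  homology of $S^{d-1}$. Then $P_L$ is homotopy equivalent to a closed smooth $d$-manifold.
\end{lemma}
\begin{proof}
  By Kervaire~\cite{Kervaire}, $L$ bounds a compact contractible PL-manifold $X$. For
  $v\in V$ let $X_v\subseteq\partial X$ be the cell dual to $v$. Put
  $M=(\{\pm1\}^V\times X)/\!\sim$, where $(\epsilon,p)\sim(\epsilon',p)$ if
  $\epsilon_v=\epsilon'_v$ for all $v$ with $p\notin X_v$. With $\cone(L)$ in place of $X$
  this construction gives $P_L$. As $X$ and $\cone(L)$ are homotopy equivalent relative to
  $L$, we get $M\simeq P_L$.

  Write $V=\{v_1,\dots,v_r\}$. There are compact PL-manifolds $X=M_0,M_1,\dots,M_r=M$ such
  that $M_j$ is the double of $M_{j-1}$ along the union $F_j\subseteq\partial M_{j-1}$ of
  the copies of $X_{v_j}$, and $M_r$ is closed. This double is PL-homeomorphic to the
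  codimension zero submanifold $M_{j-1}\times\{0,1\}\cup F_j\times[0,1]$ of
  $\partial(M_{j-1}\times[0,1])$. The stable PL tangent bundle of $X$ is trivial, so by
  induction the same holds for $M$. Hence $M$ is smoothable~\cite{HM}.
\end{proof}

\subsection{Morse theory}

The following is a special case of the game in~\cite{JNW}. Balanced states of this kind are
also used in~\cite{LMSSW,IMN}.

\begin{definition}\label{def:pairing}
  A \emph{pairing} on a flag complex $L$ is a non-empty family of disjoint pairs of
  distinct non-adjacent vertices. A set of vertices is \emph{balanced} if it contains
  exactly one vertex of each pair. There is no condition on the unpaired vertices.
\end{definition}

\begin{lemma}\label{lem:Morse}
  Suppose that a finite flag complex $L$ has a pairing for which every balanced set spans
  an acyclic full subcomplex. Then $C_L$ maps onto $\IZ$ with kernel of type $\FP$.
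\end{lemma}
\begin{proof}
  Denote the coordinates on $P_L$ by $y_v$. For a pair $\{v,w\}$ the map $(y_v,y_w)$ sends
  $P_L$ to the boundary of the square $[-1,1]^2$, because $v$ and $w$ are not adjacent.
  Identify this boundary with $\IR/8\IZ$ by arc length, and call the resulting map
  $f_{\{v,w\}}$. Define
  \[
    f=\sum_{\text{pairs }\{v,w\}}f_{\{v,w\}}+\sum_{v\text{ unpaired}}y_v
    \colon P_L\to\IR/8\IZ.
  \]
  Fix a pair and set all other coordinates equal to $1$. This gives a loop in $P_L$ on
  which $f$ has degree one, so $\pi_1(f)\colon C_L\to\IZ$ is surjective.

  A lift $\widetilde{f}\colon\widetilde{P_L}\to\IR$ is affine on cubes, non-constant on
  edges, and integral on vertices. So it is a Morse function in the sense of~\cite{BB}. At
  any vertex, the edges along which $\widetilde f$ increases form a balanced set $U$, and
  $V\setminus U$ is balanced as well. The ascending and descending links are the full
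  subcomplexes spanned by these two sets, so they are acyclic. By~\cite[Theorem~4.1]{BB},
  if all these links are acyclic, then the kernel acts freely and cocompactly on an acyclic
  complex. In particular it is of type $\FP$.
\end{proof}

We write $|P|$ for the order complex of a finite poset $P$. It is always a flag complex.
Order preserving maps $f$ and $g$ with $f\le g$ induce homotopic maps. We also need
Quillen's fibre lemma.

\begin{lemma}[{\cite[Proposition~1.6]{Quillen}}]\label{lem:Quillen}
  An order preserving map $f\colon P\to P'$ of finite posets induces a homotopy equivalence
  if $|f^{-1}(P'_{\le p})|$ is contractible for every $p\in P'$.
\end{lemma}

\section{Aspherical counterexamples with RFRS fundamental group}\label{sec:main}

\begin{theorem}\label{the:main}
  For every $d\ge5$ there is a connected closed aspherical smooth manifold $M$ of dimension
  $d$ whose fundamental group $G$ has the following properties:
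  \begin{enumerate}
  \item\label{the:main:RFRS} $G$ is the commutator subgroup of a right-angled Coxeter
    group. In particular it is compact special, \RFRS, and residually (torsionfree and
    nilpotent);
  \item\label{the:main:FP} There is an epimorphism $\phi\colon G\to\IZ$ whose kernel is of
    type $\FP$;
  \item\label{the:main:Betti} We have $b_n^{(2)}(G;\cald_{F[G]})=0$ for every $n\ge0$ and
    every field $F$;
  \item\label{the:main:normal} No subgroup of finite index in $G$ has an infinite finitely
    presented normal subgroup of infinite index. In particular $G$ does not virtually
    $\F_2$-fibre;
  \item\label{the:main:not_fibring} No closed manifold homotopy equivalent to $M$ virtually
    fibres over $S^1$, smoothly or topologically.
  \end{enumerate}
\end{theorem}

\subsection{Preparation for the proof of Theorem~\ref{the:main}}

The Poincar\'e homology $3$-sphere has a cell structure with a single $3$-cell, a
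dodecahedron. Subdivide it to a triangulation $T$ in which the $2$-skeleton of this cell
structure is a full subcomplex $K$. All that we use is that $K$ is an acyclic full
subcomplex of a closed triangulated $3$-manifold $T$, that $\dim K=2$, and that
$\pi_1(K)\neq1$.

Let $\calk$ be the poset of non-empty simplices of $K$. Let $\calb$ be the poset of those
simplices of $T$ which meet $K$ but do not lie in $K$. Since $K$ is full, every $u\in\calb$
is a join $u=\pi(u)\ast y(u)$, where $\pi(u)=u\cap K\in\calk$ and $y(u)$ is a non-empty
simplex disjoint from $K$.

\begin{definition}\label{def:L}
  For $m\ge1$ consider the set
  \[
    \call_m=\bigl(\calk\times\{1,\dots,m\}\times\{+,-\}\bigr)\amalg\calb
  \]
  with the partial order whose only relations are the following:
  \begin{itemize}
  \item $(x,i,\epsilon)\le(x',i',\epsilon')$ if $x\subseteq x'$ and either $i<i'$ or
    $(i,\epsilon)=(i',\epsilon')$;
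  \item $(x,i,\epsilon)<u$ for $u\in\calb$ if $x\subseteq u$;
  \item $u\le u'$ for $u,u'\in\calb$ if $u\subseteq u'$.
  \end{itemize}
  Let $L_m$ be the flag complex $|\call_m|$.
\end{definition}

\begin{lemma}\label{lem:homology_sphere}
  The complex $L_m$ is PL-homeomorphic to the boundary of a compact PL-manifold $N$ of
  dimension $m+3$ with spine $K$. It has the integral homology of $S^{m+2}$. The map
  $\pi_1(L_m)\to\pi_1(N)=\pi_1(K)$ is surjective, and it is bijective if $m\ge2$.
\end{lemma}
\begin{proof}
  Let $S$ be the $(m-1)$-sphere, triangulated as the boundary of the cross-polytope. It has
  a regular cell structure with two hemispheres $e_i^+$ and $e_i^-$ of dimension $i-1$ for
  each $1\le i\le m$, and these are subcomplexes. In the join $J=T\ast S$, every simplex
  not contained in $S$ has a PL-sphere as its link. So $J\setminus S$ is a PL-manifold of
  dimension $m+3$.

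  Let $\lambda\colon J\to[0,1]$ be the simplicial map which is $0$ on the vertices of $K$
  and $1$ on all other vertices. As $K$ is full in $J$, the set $N=\lambda^{-1}([0,1/2])$
  is a regular neighbourhood of $K$ in $J\setminus S$, with
  $\partial N=\lambda^{-1}(1/2)$, see~\cite[Chapter~3]{RS}. Since $N$ is acyclic,
  $\partial N$ is a homology sphere by Poincar\'e duality. The space $N\setminus K$
  deformation retracts onto $\partial N$, and $K$ has codimension $m+1$. So the claims
  about fundamental groups follow from general position.

  It remains to identify $\partial N$ with $L_m$. The simplices of $J$ that meet
  $\partial N$ are the joins $x\ast y\ast\rho$ with the following properties: $x\in\calk$;
  $y$ is disjoint from $K$ and $x\ast y$ is a simplex of $T$; $\rho$ is a simplex of $S$;
  and one of $y$ and $\rho$, but not both, may be empty. Such a simplex meets $\partial N$
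  in the convex cell $x\times(y\ast\rho)$. We collect these convex cells into the PL-balls
  \[
    x\times e_i^{\epsilon}\quad(x\in\calk,\ 1\le i\le m,\ \epsilon=\pm)
    \qquad\text{and}\qquad
    \pi(u)\times\bigl(y(u)\ast S\bigr)\quad(u\in\calb).
  \]
  If $y$ is empty, then the interior of $x\times(y\ast\rho)$ lies in the interior of
  exactly one ball of the first kind. Otherwise it lies in the interior of the ball indexed
  by $u=x\ast y$. So the interiors of the balls partition $\partial N$. The boundary of
  $y\ast S$ is $\partial y\ast S$, which is the union of $S$ and the balls $y'\ast S$ for
  the non-empty proper faces $y'$ of $y$. Hence the balls form a regular cell structure on
  $\partial N$, and its face poset is $\call_m$. Starring the cells in order of increasing
  dimension gives a PL-homeomorphism $L_m\cong\partial N$.
\end{proof}

We equip $L_m$ with the pairing that consists of
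\begin{itemize}
\item the pairs $\{(x,i,+),(x,i,-)\}$ for $x\in\calk$ and $1\le i\le m$, and
\item for each triangle $x$ of $K$, the pair of tetrahedra of $T$ that contain $x$.
\end{itemize}
Such a tetrahedron $u$ lies in $\calb$ and satisfies $\pi(u)=x$, because $\dim K=2$. Hence
the pairs are disjoint. The two members of a pair are incomparable, so they are not adjacent
in $L_m$. The full subcomplex of $L_m$ spanned by a subset $U\subseteq\call_m$ is $|U|$.
The next lemma is the main point of the construction.

\begin{lemma}\label{lem:states}
  If $m\ge2$, then $|U|$ is homotopy equivalent to $K$ for every balanced set
  $U\subseteq\call_m$.
\end{lemma}
\begin{proof}
  For $x\in\calk$ let $x(i)$ be the one element of $U$ of the form $(x,i,\pm)$. If
  $x'\subseteq x$ and $i'<i$, then $x'(i')<x(i)$, whatever the signs are. Put
  \[
    U_x=\{x'(i)\mid x'\in\calk,\ x'\subseteq x,\ 1\le i\le m\}.
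  \]

  We first show that $|U_x|$ is contractible if $\dim x\le1$. If $x$ is a vertex, then
  $U_x$ is a non-empty chain. Let $x$ be an edge with vertices $a$ and $b$. Since $m\ge2$,
  we can define $r\colon U_x\to U_x$ by sending $a(m)$ to $a(m-1)$ and $b(m)$ to $b(m-1)$
  and fixing all other elements. The elements below $a(m)$ are $a(1),\dots,a(m-1)$, and the
  only element of $U_x$ which can lie above $a(m)$ is $x(m)$. The same holds for $b$. So
  $r$ preserves the order. We have $p\ge r(p)\le x(m)$ for all $p\in U_x$, and thus the
  identity of $|U_x|$ is nullhomotopic.

  For a triangle $x$ of $K$, let $u_x$ be the one tetrahedron in $U$ that contains $x$. Let
  $U'\subseteq U$ consist of all elements $x(i)$ and all elements $u_x$. We apply
  Lemma~\ref{lem:Quillen} to the inclusion $U'\to U$. For $p\in U'$ the poset
  $U'\cap U_{\le p}$ has the maximum $p$. Let $p\in U\setminus U'$. Then $p\in\calb$, and
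  $\dim\pi(p)\le1$, since $\pi(p)$ can be a triangle $x$ only if $p=u_x$. No tetrahedron
  lies strictly below $p$. So $U'\cap U_{\le p}=U_{\pi(p)}$, which is contractible by the
  previous paragraph. Hence $|U'|\simeq|U|$.

  Finally consider the order preserving map $U'\to\calk$ which sends $x(i)$ and $u_x$ to
  $x$. If $\dim x\le1$, then the preimage of $\calk_{\le x}$ is $U_x$. If $x$ is a
  triangle, then the preimage is $U_x\cup\{u_x\}$, which has the maximum $u_x$. In both
  cases it is contractible. Lemma~\ref{lem:Quillen} gives $|U'|\simeq|\calk|\cong K$.
\end{proof}

\subsection{Proof of Theorem~\ref{the:main}}

\begin{proof}[Proof of Theorem~\ref{the:main}]
  Put $m=d-3\ge2$ and $L=L_m$. By Lemma~\ref{lem:homology_sphere}, $L$ is a flag PL
  triangulation of a homology $(d-1)$-sphere with $\pi_1(L)\cong\pi_1(K)\neq1$.
  Lemma~\ref{lem:manifold} provides a closed smooth $d$-manifold $M\simeq P_L$. It is
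  aspherical with fundamental group $G=C_L$.

  \smallskip\noindent\eqref{the:main:RFRS} See Subsection~\ref{subsec:Coxeter}.

  \smallskip\noindent\eqref{the:main:FP} Since $K$ is acyclic, this follows from
  Lemma~\ref{lem:states} and Lemma~\ref{lem:Morse}.

  \smallskip\noindent\eqref{the:main:Betti} The kernel of $\phi$ is of type $\FP_n(F)$ for
  all $n$ and $F$, so Theorem~\ref{the:mapping_torus} applies.

  \smallskip\noindent\eqref{the:main:normal} A subgroup $H\subseteq G$ of finite index has
  finite index in $W_L$. By Theorem~\ref{the:Davis} it is not simply connected at infinity.
  It is the fundamental group of a finite cover of $M$, so Lemma~\ref{lem:obstruction}
  gives the first claim. The kernel of a homomorphism $H\to\IZ$ is infinite, because $H$ is
  torsionfree and not cyclic. This gives the second claim.

  \smallskip\noindent\eqref{the:main:not_fibring} If a finite cover of such a manifold
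  fibred, then the fundamental group of a component of the fibre would be a finitely
  presented normal subgroup, with quotient $\IZ$, of a subgroup of finite index in $G$.
  This contradicts assertion~\eqref{the:main:normal}.
\end{proof}

\begin{remark}\label{rem:PD}
  The kernel of $\phi$ is a Poincar\'e duality group of dimension $d-1$, because it is of
  type $\FP$ and $H^i(\ker\phi;\IZ[\ker\phi])\cong H^{i+1}(G;\IZ[G])$ by~\cite{FIK}. It is
  not finitely presented. Poincar\'e duality groups of dimension at least four without a
  finite presentation were first constructed by Davis~\cite{Davis98}.
\end{remark}

The passage from a double to a cone in the next proof is a known device,
see~\cite{ADG,DJ}.

\begin{addendum}\label{add:CAT0}
  The manifold $M$ is homeomorphic to a non-positively curved cube complex.
\end{addendum}
\begin{proof}
  The reflection of $S$ exchanging $e_m^+$ and $e_m^-$ acts on $\partial N$. We star each
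  cell $\pi(u)\times(y(u)\ast S)$ at the point given by the barycentres of $\pi(u)$ and
  $y(u)$, which is fixed by the reflection. This exhibits $L=L_m$ as the double of a
  PL-manifold $L^+$ along its boundary $L_{m-1}$. Here $L^+$ is the full subcomplex obtained
  by deleting the vertices $(x,m,-)$.

  By Lemma~\ref{lem:homology_sphere}, $L_{m-1}$ is a homology sphere and
  $\pi_1(L_{m-1})\to\pi_1(L)$ is surjective. Folding retracts $L$ onto $L^+$. So $L^+$ is
  acyclic and $\pi_1(L_{m-1})\to\pi_1(L^+)$ is surjective. Therefore the flag complex
  $L'=L^+\cup\cone(L_{m-1})$ is a simply connected homology manifold with the homology of
  $S^{d-1}$. By a theorem of Edwards, a polyhedral homology manifold of dimension at least
  five with simply connected vertex links is a topological manifold,
  see~\cite[Section~10.4]{DavisBook}. Hence the CAT(0) cube complex $\widetilde{P_{L'}}$ is
  a topological manifold.

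  The kernel of the map $W_{L'}\to\IZ/2$ which is non-trivial on the cone vertex and
  trivial on all other vertices is $W_L$. So $G$ acts freely and cocompactly on
  $\widetilde{P_{L'}}$. The quotient is homeomorphic to $M$, since closed aspherical
  manifolds of dimension at least five with the same CAT(0) fundamental group are
  homeomorphic~\cite{BL}.
\end{proof}

\section{Products}\label{sec:products}

Hughes, Leary and L\"uck construct closed manifolds which do not virtually fibre but whose
product fibres~\cite[Theorem~6.1]{HLL}. Their manifolds are not aspherical. They ask whether
a product of two closed aspherical smooth manifolds can fibre when neither factor fibres,
and whether it can virtually fibre when neither factor virtually fibres. Both answers are
yes.

\begin{theorem}\label{the:products}
  Let $M$ be a manifold as in Theorem~\ref{the:main}. Let $Y$ be a connected closed
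  aspherical smooth manifold whose fundamental group is a Farrell--Jones group. Then
  $M\times Y$ fibres over $S^1$ if and only if $b_1(Y)>0$.

  In particular $M\times Y$ fibres if $Y=M$, or if $Y$ is a closed orientable surface of
  genus at least two. In these cases neither factor virtually fibres.
\end{theorem}
\begin{proof}
  Put $\Pi=\pi_1(Y)$. Suppose that $b_1(Y)=0$. Then the kernel of an epimorphism
  $G\times\Pi\to\IZ$ retracts onto the kernel of an epimorphism $G\to\IZ$. By
  Theorem~\ref{the:main}~\eqref{the:main:normal} it is not finitely presented, so
  $M\times Y$ does not fibre.

  Now let $\psi\colon\Pi\to\IZ$ be an epimorphism. Let $\Delta=\ker\phi$, and let $\Gamma$
  be the kernel of the epimorphism $G\times\Pi\to\IZ$, $(g,y)\mapsto\phi(g)-\psi(y)$. There
  is an exact sequence $1\to\Delta\to\Gamma\to\Pi\to1$. Both $\Delta$ and $\Pi$ are of type
  $\FP$, hence so is $\Gamma$.

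  Next we show that $\Gamma$ is finitely presented. This is an easy case of the asymmetric
  1-2-3 Theorem of~\cite{BHMS}. Choose $t\in G$ and $\tau\in\Pi$ with
  $\phi(t)=\psi(\tau)=1$. Choose generators $a_1,\dots,a_r$ of $\Delta$, and elements
  $y_1,\dots,y_s\in\ker\psi$ which together with $\tau$ generate $\Pi$. The group
  \[
    \Gamma'=(G\ast\Pi)\big/\bigl\langle\!\bigl\langle\,t\tau^{-1},\ [a_i,y_j]
    \text{ for all }i,j\,\bigr\rangle\!\bigr\rangle
  \]
  is finitely presented. It maps to $\Gamma$ by $g\mapsto(g,\tau^{\phi(g)})$ and
  $y\mapsto(t^{\psi(y)},y)$. The image of $\Delta$ in $\Gamma'$ is normalised by $G$ and
  centralised by the $y_j$. So it is normal, and the quotient is $\Pi$. The map
  $\Gamma'\to\Gamma$ induces the identity on $\Delta$ and on $\Pi$, and is therefore an
  isomorphism.

  As $G$ is a CAT(0)-group, $G\times\Pi$ is a Farrell--Jones group, and
  $\dim(M\times Y)\ge6$. Theorem~\ref{the:Farrell} shows that $M\times Y$ fibres. For the
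  last claim, note that $M$ and the surfaces in question have CAT(0) fundamental groups and
  positive first Betti number, and that these surfaces have non-zero Euler characteristic.
\end{proof}

\section{Fibring over the integers}\label{sec:integral}

The theorems of Fisher and of Fisher--Italiano--Kielak produce kernels with good finiteness
properties over fields. Two further steps would be needed to reach the hypothesis of
Theorem~\ref{the:Farrell}: from fields to $\IZ$, and from type $\FP$ to finite
presentability. Theorem~\ref{the:main} shows that the second step fails. For general
\RFRS-groups the first fails too.

\begin{theorem}\label{the:integral}
  There is a \RFRS-group $G$ of type $\F$ with the following properties:
  \begin{enumerate}
  \item\label{the:integral:Betti} We have $b_n^{(2)}(G;\cald_{F[G]})=0$ for every $n\ge0$
    and every field $F$;
  \item\label{the:integral:FP2} $G$ does not virtually $\FP_2(\IZ)$-fibre.
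  \end{enumerate}
\end{theorem}

We borrow from~\cite[Section~3]{HLL} the idea of using a linear polynomial with coprime
non-unit coefficients. We realise it in a graph-wreath product in the sense of~\cite{KM}.

\subsection{Preparation for the proof of Theorem~\ref{the:integral}}

Let $Z$ be a flag triangulation of the presentation complex of
$\langle a,t\mid ta^2t^{-1}=a^3\rangle$. Let $\overline Z$ be its infinite cyclic cover for
$a\mapsto0$, $t\mapsto1$, and put $\Lambda=\IZ[t,t^{-1}]$. The reduced homology of
$\overline Z$ is concentrated in degree one, where it is the torsionfree abelian group
$\Lambda/(2t-3)\cong\IZ[1/6]$. Let $A$ be the right-angled Artin group on the infinite flag
complex $\overline Z$. In this section $G$ denotes $A\rtimes\langle t\rangle$, where $t$
permutes the generators by the deck transformation.

\begin{lemma}\label{lem:wreath}
  The group $G$ is of type $\F$ and \RFRS.
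\end{lemma}
\begin{proof}
  Let $V_0$ be a set of representatives for the orbits of vertices of $\overline Z$. Choose
  $k\geq1$ such that every edge has a translate with both ends in
  $\bigcup_{j=0}^kt^jV_0$. Comparing presentations shows that $G$ is an HNN-extension of
  the right-angled Artin group on $\bigcup_{j=0}^kt^jV_0$, along the one on
  $\bigcup_{j=0}^{k-1}t^jV_0$. So $G$ is of type $\F$.

  A finitely generated group is \RFRS\ if and only if it is residually (locally indicable
  and virtually abelian), see~\cite[Theorem~6.3]{OS}. Let $A_n$ be the right-angled Artin
  group on the finite complex $\overline Z/\langle t^n\rangle$. It is \RFRS,
  see~\cite{Agol2008,KS}. Any finite full subcomplex of $\overline Z$ embeds as a full
  subcomplex of $\overline Z/\langle t^n\rangle$ for large $n$. So every non-trivial
  element of $A$ has a non-trivial image $b$ in some $A_n$.

  Choose a normal subgroup of $A_n$ which avoids $b$ and has locally indicable and
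  virtually abelian quotient. Let $B$ be the intersection of its finitely many images under
  powers of $t$. Then $A_n/B$ is still locally indicable and virtually abelian. So is
  $(A_n/B)\rtimes\langle t\rangle$, in which $t^n$ is central. This is a quotient of $G$ in
  which $b$ survives. Elements outside $A$ survive in $G/A\cong\IZ$.
\end{proof}

The next computation is modelled on the one for Artin groups in~\cite{DL}.

\begin{lemma}\label{lem:wreath_homology}
  Let $\calv$ be a right $\IZ[G]$-module on which $v-1$ acts bijectively for every vertex
  $v$ of $\overline Z$. Then $H_2(G;\calv)$ and $H_3(G;\calv)$ are the cokernel and the
  kernel of $2t-3$ acting on $\calv$, and all other groups $H_n(G;\calv)$ vanish.
\end{lemma}
\begin{proof}
  The Salvetti complex computes $H_*(A;\calv)$. In degree $n$ it has one copy of $\calv$
  for each simplex of $\overline Z$ with $n$ vertices, including the empty simplex. Its
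  differential is
  \[
    \partial(\xi\otimes[v_1,\dots,v_n])=\sum_{j=1}^n(-1)^{j-1}\xi(v_j-1)\otimes
    [v_1,\dots,\widehat{v_j},\dots,v_n].
  \]
  The vertices of a simplex commute. Hence
  $\xi\otimes\sigma\mapsto\xi\prod_{v\in\sigma}(v-1)\otimes\sigma$ is an isomorphism from
  this complex onto the shifted augmented simplicial chain complex
  $\calv\otimes_\IZ\widetilde C_{*-1}(\overline Z)$. It commutes with the action of $t$,
  which sends $\xi\otimes\sigma$ to $\xi t^{-1}\otimes t\sigma$. As $\Lambda/(2t-3)$ is
  torsionfree, $H_*(A;\calv)$ is concentrated in degree two, where it equals
  $\calv\otimes_\IZ\Lambda/(2t-3)$. The Hochschild--Serre spectral sequence now gives
  $H_n(G;\calv)\cong\Tor_{n-2}^\Lambda(\calv,\Lambda/(2t-3))$.
\end{proof}

For a non-zero homomorphism $\psi\colon H\to\IZ$, the \emph{Novikov ring}
$\widehat{\IZ[H]}^\psi$ consists of the formal integral sums of elements of $H$ whose
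support meets $\psi^{-1}((-\infty,c])$ in a finite set for every $c$. If $\psi(h)\ne0$,
then $h-1$ is a unit in this ring. We use the following facts, see~\cite[Theorems~A
and~B]{BR} and~\cite[Theorems~5.3 and~6.5]{Fisher}.

\begin{theorem}\label{the:Sikorav}
  Suppose that $H$ and $\ker\psi$ are of type $\FP_2(\IZ)$. Then
  $H_2(H;\widehat{\IZ[H]}^\psi)=0$. Moreover, for any homomorphism $\chi\colon H\to\IZ$,
  the kernel of $k\psi+\chi$ is of type $\FP_2(\IZ)$ for all large $k$.
\end{theorem}

\subsection{Proof of Theorem~\ref{the:integral}}

\begin{proof}[Proof of Theorem~\ref{the:integral}]
  By Lemma~\ref{lem:wreath} it remains to prove the two assertions.

  \smallskip\noindent\eqref{the:integral:Betti} For every field $F$ the elements $v-1$ and
  $2t-3$ are non-zero in $F[G]$, hence invertible in $\cald_{F[G]}$. Apply
  Lemma~\ref{lem:wreath_homology}.

  \smallskip\noindent\eqref{the:integral:FP2} Suppose that $H\subseteq G$ has finite index
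  and that $\psi\colon H\to\IZ$ is non-zero with kernel of type $\FP_2(\IZ)$. After
  shrinking $H$ we may assume that it is normal, of index $n$ say. Let
  $\chi\colon G\to\IZ$ send $t$ and every vertex $v$ to $1$. The elements $t^n$ and
  $gv^ng^{-1}$, for $g\in G$ and vertices $v$, lie in finitely many conjugacy classes of
  $H$, and $\chi$ takes the value $n$ on all of them. By Theorem~\ref{the:Sikorav} we may
  replace $\psi$ by $k\psi+\chi|_H$ for a large $k$, and so assume that $\psi$ is non-zero
  on all these elements.

  Put $\calv=\widehat{\IZ[H]}^\psi\otimes_{\IZ[H]}\IZ[G]$. Shapiro's Lemma and
  Theorem~\ref{the:Sikorav} give $H_2(G;\calv)=0$. On the summand
  $\widehat{\IZ[H]}^\psi\otimes g$ of $\calv$, the element $v^n-1$ acts as multiplication
  by the unit $gv^ng^{-1}-1$. So $v^n-1$ acts bijectively on $\calv$, and hence so does its
  factor $v-1$. By Lemma~\ref{lem:wreath_homology}, $2t-3$ acts surjectively on $\calv$.

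  View elements of $\calv$ as formal sums of elements of $G$, and discard all terms outside
  $\langle t\rangle$. This defines a surjection of right $\Lambda$-modules from $\calv$
  onto $\IZ((t))$ or onto $\IZ((t^{-1}))$, according to the sign of $\psi(t^n)$. But $2t-3$
  is not a unit in either ring, a contradiction.
\end{proof}

\section{Low dimensions and open questions}\label{sec:low}

\begin{remark}\label{rem:sharp}
  Theorem~\ref{the:main} has no analogue in dimension three, where
  Conjecture~\ref{con:Kielak} holds by~\cite{Agol2008}. Let $M$ be a closed aspherical
  $4$-manifold with \RFRS\ fundamental group and vanishing $L^2$-Betti numbers. Fisher,
  Italiano and Kielak~\cite{FIK} prove that a subgroup of finite index in $\pi_1(M)$ maps
  onto $\IZ$ with kernel a Poincar\'e duality group of dimension three. So
  Theorem~\ref{the:main} for $d=4$ would give such a group which is not finitely presented.
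  To our knowledge it is unknown whether one exists.
\end{remark}

\begin{remark}\label{rem:exotic}
  For smooth fibre bundles there is another possible obstruction in dimension four. If a
  closed aspherical smooth $4$-manifold virtually fibres smoothly, then the fibre is
  covered by $\IR^3$ by geometrisation, so the universal cover of the manifold is
  diffeomorphic to $\IR^4$. Hence, if $\Sigma$ is a homotopy $4$-sphere such that
  $T^4\#\Sigma$ is covered by an exotic $\IR^4$, then $T^4\#\Sigma$ is a counterexample to
  the smooth form of Conjecture~\ref{con:Kielak}. Such a $\Sigma$ is obtained
  in~\cite{Conditional}, conditionally on recently proposed constructions of exotic
  four-spheres. We have not verified that work, and none of our results depends on it. If
  it is correct, then the smooth form of the conjecture fails exactly in the dimensions
  $d\ge4$.
\end{remark}

Our manifolds satisfy the conclusion of a second conjecture in~\cite{KielakICM}, which
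only asks for the kernel to be a Poincar\'e duality group, see Remark~\ref{rem:PD}.
Theorem~\ref{the:integral} shows that a proof of that conjecture would have to use duality.
We leave it open, together with the case of Euclidean universal covers.

\begin{question}\label{que:open}
  Let $M$ be a closed aspherical manifold of dimension $d\ge5$ with \RFRS\ fundamental
  group, whose $L^2$-Betti numbers vanish over every field.
  \begin{enumerate}
  \item Does $\pi_1(M)$ virtually $\FP$-fibre?
  \item Does $M$ virtually fibre if its universal cover is homeomorphic to $\IR^d$?
  \end{enumerate}
\end{question}

\end{document}
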